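\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\trdeg}{trdeg}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Polynomials with a Given Field Discriminant]
{The Optimal Exponent for Polynomials with a Given Field Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
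Fix $n\ge 2$. We show that, uniformly in $\Delta$, at most $H^{1+o(1)}$ monic irreducible integer polynomials of degree $n$ and height less than $H$ define a field of discriminant $\Delta$. The exponent $1$ is best possible, and it replaces exponents larger than $n-2/3$ due to Dietmann, Ostafe and Shparlinski. For field discriminants of size at most $D$ we obtain the bound $H^{1+o(1)}D^{1/2}$. It follows that there are at most $D^{1+o(1)}$ number fields of degree $n$ with discriminant of size at most $D$. The Diophantine input is the recent uniform Bombieri--Lang theorem of Alp\"oge et al.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $\cI_n$ be the set of irreducible polynomials
$$
f=X^n+a_{n-1}X^{n-1}+\ldots+a_1X+a_0\in\Z[X],
$$
and let $\cI_n(H)$ consist of those with $|a_0|,\ldots,|a_{n-1}|<H$. For $f\in\cI_n$ with a root $\alpha$, write $\Delta(f)$ for the discriminant of the field $\Q(\alpha)$. We are interested in
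\begin{align*}
N_n(H,\Delta)&=\#\{f\in\cI_n(H):~\Delta(f)=\Delta\},\\
M_n(H,D)&=\#\{f\in\cI_n(H):~|\Delta(f)|\le D\}.
\end{align*}

These functions were introduced by Dietmann, Ostafe and Shparlinski. Their main result~\cite[Theorem~1.1]{DOS} gives, uniformly in $\Delta$,
$$
N_n(H,\Delta)\le
\begin{cases}
H^{n-2n/(3n+3)+o(1)}, & n\ge 5,\\
H^{n-n/(2n-1)+o(1)}, & n=3,4,
\end{cases}
$$
and also $N_n(H,\Delta)\le H^{n-2+\sqrt2+o(1)}$ when $\Delta$ avoids certain square classes.

There has since been much progress when $\Delta$ is a square, because the Galois group of $f$ is then smaller than $S_n$. The number of $f\in\cI_n(H)$ with Galois group other than $S_n$ was bounded by $H^{n-2/3+2/(3n+3)+o(1)}$ in~\cite{AGLLSZ}, and by $O(H^{n-1})$ by Bhargava~\cite{Bha}. Very recently Ben-Porath~\cite{BP} reached $O(H^{\lceil n/2\rceil+1})$ for $n\ge6$, and announced the exponent $\lceil n/2\rceil+o(1)$ for $n\ge 8$, using the uniform Bombieri--Lang theorem of Alp\"oge et al.~\cite{Alp}. He also describes related work of Anderson et al.\ and of Entin.

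No argument that uses only the square class of $\Delta$ can give an exponent below $n/4$. Indeed, for $n\ge 4$, Bary-Soroker, Ben-Porath and Matei~\cite{BBM} found $\gg H^{n/4}$ polynomials in $\cI_n(H)$ with Galois group $A_n$. On the other hand, Lemke Oliver and Thorne~\cite{LOT1} showed that any one field is defined by only $O(H(\log H)^{n-1})$ polynomials in $\cI_n(H)$. It is conjectured that at most $|\Delta|^{o(1)}$ fields of degree $n$ have discriminant $\Delta$, see~\cite{Duke}. So the true exponent for $N_n(H,\Delta)$ should be $1$.

We prove that this is the case, for every $n$ and uniformly in $\Delta$, without appealing to that conjecture.

All our upper bounds rest on the uniform Bombieri--Lang theorem, which we use as a black box. According to~\cite[Remark~2.17]{BP}, its proof is at present available as a Lean formalisation and not as a conventional text. We quote it, and the consequence that we need, from~\cite{BP} in Section~\ref{sec:BL}. Everything else is classical or is proved below.

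\subsection{Notation}

The degree $n\ge2$ is fixed. We write $U\ll V$, $V\gg U$ or $U=O(V)$ if $|U|\le cV$ with a constant $c$. In the results of this section $c$ depends only on $n$. In the proofs it may also depend on $\eps$ and on the varieties under discussion. A bound $U\le VH^{o(1)}$ means that for every $\eps>0$ we have $U\le c(n,\eps)VH^{\eps}$.

We write $\Disc(f)$ for the discriminant of the polynomial $f$. Thus $\Disc(f)/\Delta(f)$ is the square of a positive integer, and $\Disc(f)\ll H^{2n-2}$ on $\cI_n(H)$. The product of the primes that ramify in $\Q(\alpha)$ is denoted by $\rho(f)$.

We put $\Bbbk=\overline{\Q}$. Varieties, and their irreducibility, are taken over $\Bbbk$ unless we say otherwise. A monic polynomial of degree $n$ is identified with the point $(a_0,\ldots,a_{n-1})$ of $\A^n$.

\subsection{Counting polynomials}

The main result is the following.

\begin{theorem}
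\label{thm:N}
For $n\ge2$ we have, uniformly in $\Delta$,
$$
N_n(H,\Delta)\le H^{1+o(1)}.
$$
Moreover, $\max_\Delta N_n(H,\Delta)\gg H$ for large $H$, so the exponent is optimal.
\end{theorem}

Summing over $\Delta$ loses a factor $D$. We can reduce this to $D^{1/2}$.

\begin{theorem}
\label{thm:M}
For $n\ge2$ we have, uniformly in $D\ge1$,
$$
M_n(H,D)\le H^{1+o(1)}D^{1/2}.
$$
\end{theorem}

This is nontrivial for all $D\le H^{2n-2-\eps}$, whereas~\cite[Theorem~1.2]{DOS} needs $D\le H^{2n/(3n+2)-\eps}$. Up to the factor $H^{o(1)}$ it is attained at both ends of the range, that is, when $D$ is a large constant and when $D$ is a large multiple of $H^{2n-2}$.

Both theorems come from a finer statement. For an integer $a$ and an interval $\cJ$, put
$$
T_n(H,a,\cJ)=\#\{f\in\cI_n(H):~f(0)=a,\ \rho(f)\in\cJ\}.
$$

\begin{theorem}
\label{thm:T}
For $n\ge2$, uniformly over integers $a$ and intervals $\cJ$ of length $R\ge1$, we have
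$$
T_n(H,a,\cJ)\le R^{1/2}H^{o(1)}.
$$
\end{theorem}

In particular, the constant term and the set of ramified primes determine $f\in\cI_n(H)$ up to $H^{o(1)}$ possibilities.

\begin{rem}
The same primes ramify in $\Q(\alpha)$ and in its normal closure. So the upper bounds of Theorems~\ref{thm:N} and~\ref{thm:M} hold, with the same proofs, for the discriminants of splitting fields considered in~\cite[Remark~1.3]{DOS}.
\end{rem}

We outline the proof. Following Ben-Porath~\cite{BP}, we turn a differential form with controlled poles into a bound for integral points outside a proper closed subset. That subset is unknown, so we need a good form on \emph{every} variety $Y$ of polynomials. There are two new ingredients.

The first is the determinant of the quadratic form $\sum_i(d\alpha_i/\alpha_i)^2$ on $Y$, where the $\alpha_i$ are the roots. It never vanishes identically, and after multiplication by $a_0^2$ its only poles at finite distance lie along the finitely many branch divisors, however singular $Y$ may be.

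The second removes these poles. Apart from the ramified primes and the prime factors of one auxiliary function, the equation of a branch divisor takes squarefull values at our points. Writing these values as a square times a cube lifts the points to a variety on which the poles disappear.

\subsection{Counting fields and their discriminants}

Every field is defined by many polynomials of moderate height, so our theorems also bound the number of fields.

\begin{cor}
\label{cor:fields}
Let $n\ge2$. Up to isomorphism, there are at most $D^{1+o(1)}$ number fields of degree $n$ whose discriminant has absolute value at most $D$, and at most $|\Delta|^{1/2+o(1)}$ whose discriminant equals $\Delta$.
\end{cor}

The exponent $1$ in the first bound is the conjectured one, see~\cite{ElVe}, and it was known for $n\le 5$. For general $n$ it may be compared with the exponents $(n+2)/4$ of Schmidt~\cite{Sch} and $O((\log n)^2)$ of Lemke Oliver and Thorne~\cite{LOT2}.

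For $n\equiv1\pmod 4$, it is shown in~\cite[Corollary~1.6]{DOS} that $\Delta(f)$ takes at least $H^{1+o(1)}$ values on $\cI_n(H)$. We obtain the correct exponent.

\begin{cor}
\label{cor:distinct}
For $n\ge3$ we have
$$
\#\{\Delta(f):~f\in\cI_n(H)\}=H^{n+o(1)}\qquad\text{as } H\to\infty.
$$
\end{cor}

\section{Preparations}

\subsection{Rational points on varieties of general type}
\label{sec:BL}

An irreducible variety of positive dimension is of \emph{general type} if a smooth projective model of it has big canonical class. The following is the uniform Bombieri--Lang theorem of~\cite{Alp}, as stated in~\cite[Theorem~2.16]{BP}.

\begin{lemma}
\label{lem:UBL}
For every integer $b\ge1$ there is a constant $C_b$ with the following property. Let $s\le b$, and let $U\subseteq\A^s$ be cut out by polynomials over $\Bbbk$ of degree at most $b$. Then $U\cap\Q^s$ is covered by at most $C_b$ irreducible closed subsets of $U$, each cut out by polynomials of degree at most $C_b$, and each either a point or a variety of positive dimension that is not of general type.
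\end{lemma}

We use only the next consequence, which is~\cite[Proposition~3.6]{BP} with the finite morphism there taken to be a closed embedding.

\begin{lemma}
\label{lem:fibres}
Let $U\subseteq\A^s$ be an irreducible closed subvariety defined over $\Q$, and let $1\le N<\dim U$. Suppose that the projection $U\to\A^N$ onto some $N$ of the coordinates is dominant, and that its geometric generic fibre is irreducible and of general type. Then there are a closed subset $U_0\subsetneq U$ and a constant $C$ such that the fibre over any point of $\Z^N$ has at most $C$ rational points outside $U_0$.
\end{lemma}

\subsection{Valuations and differential forms}
\label{sec:val}

Let $F$ be a finitely generated extension of $\Bbbk$ of transcendence degree $r\ge1$. All differentials are taken over $\Bbbk$. A \emph{divisorial valuation} of $F$ is a surjective valuation $v:F^*\to\Z$, trivial on $\Bbbk$, whose residue field has transcendence degree $r-1$. By a theorem of Zariski~\cite[Lemma~2.45]{KM}, these are the orders of vanishing along prime divisors on normal models of $F$.

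Let $\cO_v$ be the valuation ring and $t$ a uniformiser. Choose $s_2,\ldots,s_r\in\cO_v$ whose residues form a transcendence basis of the residue field. Then $dt,ds_2,\ldots,ds_r$ is a basis of the module of differentials of $\cO_v$. It follows that the $\cO_v$-module $\cL_v$ spanned by all $dg/g$, $g\in F^*$, has the basis
\begin{equation}
\label{eq:basis}
dt/t,\ ds_2,\ \ldots,\ ds_r.
\end{equation}

An \emph{$m$-canonical form} on $F$ is an expression $g\eta^{\otimes m}$ with $g\in F$ and $\eta$ an $r$-form. For $m=2$ we call it \emph{bicanonical}. If $\omega$ is a differential form of any degree, or an $m$-canonical form, we expand it using~\eqref{eq:basis} and let $v(\omega)$ be the least valuation of a coefficient. This depends only on $\cL_v$, and
$$
v(dg/g)\ge0,\qquad v(\eta\wedge\theta)\ge v(\eta)+v(\theta).
$$
With this logarithmic normalisation, an $m$-canonical form $\omega$ is regular along the divisor corresponding to $v$ exactly when $v(\omega)\ge m$.

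Now let $E/F$ be finitely generated, of transcendence degree $h\ge0$. For a bicanonical form $\omega=g\eta^{\otimes2}$ on $F$ and an $h$-form $\theta$ on $E$, we define a bicanonical form on $E$ by
$$
\omega*\theta=g\,(\eta\wedge\theta)^{\otimes2}.
$$
Let $w$ be a divisorial valuation of $E$. By Abhyankar's inequality, either $w$ is trivial on $F$, or $w|_F=ev$ with $v$ divisorial and $e\ge1$ an integer. In the second case $\cL_v\subseteq\cL_w$, and in the first case every $1$-form of $F$ lies in $\cL_w$. Hence
\begin{equation}
\label{eq:pullback}
w(\omega*\theta)\ge e\,v(\omega)+2w(\theta),
\end{equation}
where $e\,v(\omega)$ is read as $0$ if $w$ is trivial on $F$. A wedge product of differentials of elements of $\cO_w$ is regular at $w$, so we also have
\begin{equation}
\label{eq:trivial}
w\bigl(\omega*(dg_1\wedge\ldots\wedge dg_h)\bigr)\ge2
\quad\text{if $w|_F$ is trivial and all $g_j\in\cO_w$.}
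\end{equation}

\subsection{Integral points in boxes}

The next lemma is a version, for boxes with unequal sides and arbitrary centres, of the slicing argument of Ben-Porath~\cite{BP}. The use of high powers of auxiliary variables is his idea, sketched in~\cite[Section~1.3]{BP}.

\begin{lemma}
\label{lem:count}
Let $V\subseteq\A^N$ be an irreducible closed subvariety of positive dimension, defined over $\Q$, with coordinates $x_1,\ldots,x_N$. Let $\lambda_1,\ldots,\lambda_N\ge0$. Suppose that there is a bicanonical form $\omega\ne0$ on $F=\Bbbk(V)$ such that every divisorial valuation $v$ of $F$ satisfies
\begin{itemize}
\item[(i)] $v(\omega)\ge2\sum_i\lambda_i\min\{0,v(x_i)\}$;
\item[(ii)] $v(\omega)\ge2$, provided that $v(x_i)\ge0$ for all $i$.
\end{itemize}
Then for every $\eps>0$ there is a closed subset $V_0\subsetneq V$ such that any product of intervals of lengths $B_1,\ldots,B_N\ge1$ contains
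$$
O\bigl(B_1^{\lambda_1+\eps}\cdots B_N^{\lambda_N+\eps}\bigr)
$$
integral points of $V\setminus V_0$. The implied constant does not depend on the intervals.
\end{lemma}

\begin{proof}
We may repeat a coordinate and share its weight $\lambda_i$ among the copies, so we assume that all $\lambda_i\le1/2$. Fix an integer $\ell\ge\max\{10,3/\eps\}$ and put $h_i=\ell-2-\lceil\lambda_i\ell\rceil$. Then
\begin{equation}
\label{eq:h}
h_i\ge2,\qquad \ell-h_i-\lambda_i\ell\ge2,\qquad 1-h_i/\ell\le\lambda_i+\eps.
\end{equation}
Introduce new variables $u_{ij}$, $1\le i\le N$, $1\le j\le h_i$, and the functions
\begin{equation}
\label{eq:c}
c_i=x_i+u_{i1}^\ell+\ldots+u_{ih_i}^\ell,\qquad i=1,\ldots,N.
\end{equation}
Let $U=V\times\A^{h_1+\ldots+h_N}$, embedded in affine space by the coordinates $(x,u,c)$, and let $E=\Bbbk(U)$. We check that Lemma~\ref{lem:fibres} applies to the dominant map $c:U\to\A^N$.

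The geometric generic fibre is given over $V$ by the equations~\eqref{eq:c}, where the $c_i$ are now constants transcendental over $\Bbbk$. These equations are monic in the $u_{i1}$, so the fibre is flat over $V$. Over the generic point of $V$ it is a product of hypersurfaces $\sum_ju_{ij}^\ell=c_i-x_i$. They are geometrically integral, since $c_i-x_i\ne0$ and $h_i\ge2$. So the fibre is irreducible.

To prove that it is of general type, put
$$
\theta_i=du_{i1}\wedge\ldots\wedge du_{ih_i},\qquad
\Phi=\omega*(\theta_1\wedge\ldots\wedge\theta_N)\ne0.
$$
Let $w$ be a divisorial valuation of $E$ that is trivial on $\Bbbk(c)=\Bbbk(c_1,\ldots,c_N)$, and set
$$
P_i=\max\{0,-w(u_{i1}),\ldots,-w(u_{ih_i})\},\qquad P=P_1+\ldots+P_N.
$$
By~\eqref{eq:c} we have $w(x_i)\ge-\ell P_i$. We claim that
\begin{equation}
\label{eq:Phi}
w(\Phi)\ge2+2P.
\end{equation}

If $P=0$, then all $x_i$ and $u_{ij}$ lie in $\cO_w$. The claim follows from~\eqref{eq:trivial} if $w|_F$ is trivial, and from~(ii) and~\eqref{eq:pullback} otherwise.

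Suppose that $P\ge1$. If $P_i=0$, then $w(\theta_i)\ge0$. If $P_i>0$, we number the variables so that $w(u_{i1})=-P_i$. The wedge product of $dx_i$ with a form of top degree on $F$ is zero, so in the definition of $\Phi$ we may replace $\theta_i$ by
$$
\theta_i'=\frac{dc_i\wedge du_{i2}\wedge\ldots\wedge du_{ih_i}}{\ell u_{i1}^{\ell-1}}.
$$
As $w(c_i)=0$, we have
$$
w(\theta_i')\ge(\ell-1)P_i-(h_i-1)P_i=(\ell-h_i)P_i.
$$
Now~(i), \eqref{eq:pullback} and~\eqref{eq:h} give
$$
w(\Phi)\ge2\sum_{i=1}^N(\ell-h_i-\lambda_i\ell)P_i\ge4P\ge2+2P,
$$
which proves~\eqref{eq:Phi}.

Let $g$ be one of the functions $1$, $x_i$, $u_{ij}$. Then $w(g)\ge-\ell P$, and so $w(g\Phi^{\otimes\ell})\ge2\ell$. Take a smooth projective model of $E$ over $\Bbbk(c)$. Each of its prime divisors gives a valuation $w$ as above, and for such $w$ we can include $c_1,\ldots,c_N$ among the $s_j$ in~\eqref{eq:basis}. Therefore the forms
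$$
g\Phi^{\otimes\ell}/(dc_1\wedge\ldots\wedge dc_N)^{\otimes2\ell}
$$
are global sections of the $2\ell$-th power of the canonical bundle of this model. Their ratios generate $E$, so the canonical class is big. This remains true over an algebraic closure of $\Bbbk(c)$.

Let $U_0$ be given by Lemma~\ref{lem:fibres}. Choose a polynomial $G(x,u)$ that vanishes on $U_0$ but not on $U$, and let $V_0\subsetneq V$ be the closed set of those $x$ for which $G(x,u)$ is the zero polynomial in $u$. Take an integral point $x\in V\setminus V_0$ in the given box, and a constant $K$ that is large in terms of $\deg G$. Then at least half of the integer vectors $u$ with $1\le u_{ij}\le KB_i^{1/\ell}$ satisfy $G(x,u)\ne0$. Thus $x$ gives $\gg\prod_iB_i^{h_i/\ell}$ integral points of $U\setminus U_0$.

At all the points obtained in this way, $c_i$ is an integer in a fixed interval of length $O(B_i)$. By Lemma~\ref{lem:fibres}, there are $O(\prod_iB_i)$ of these points in total. So the number of $x$ is $O(\prod_iB_i^{1-h_i/\ell})$, and~\eqref{eq:h} completes the proof.
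\end{proof}

\subsection{A bicanonical form on families of polynomials}
\label{sec:form}

Let $Y\subseteq\A^n$ be an irreducible closed subvariety of dimension $r\ge1$. Put $F=\Bbbk(Y)$, and let
$$
\varphi=X^n+a_{n-1}X^{n-1}+\ldots+a_0\in F[X]
$$
be the generic polynomial of $Y$. We assume that $a_0\Disc(\varphi)\ne0$, and write $L=F(\alpha_1,\ldots,\alpha_n)$ for the splitting field of $\varphi$.

Call a divisorial valuation $v$ of $F$ \emph{affine} if $v(a_j)\ge0$ for all $j$. In this case let $\tau(v)\le r-1$ be the transcendence degree of the field generated over $\Bbbk$ by the residues of the $a_j$. A \emph{branch valuation} is an affine valuation that has $\tau(v)=r-1$ and ramifies in $L$.

An affine valuation with $\tau(v)=r-1$ comes from a prime divisor on the normalisation of $Y$. If it ramifies in $L$, then $\Disc(\varphi)$ vanishes on this divisor. Hence there are only finitely many branch valuations.

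\begin{lemma}
\label{lem:form}
There is a bicanonical form $\Theta\ne0$ on $F$ such that
\begin{itemize}
\item[(i)] $v(\Theta)\ge0$ for every divisorial valuation $v$;
\item[(ii)] $v(a_0^2\Theta)\ge1$ for every affine valuation $v$;
\item[(iii)] $v(a_0^2\Theta)\ge2$ for every affine valuation $v$ that is not a branch valuation.
\end{itemize}
\end{lemma}

\begin{proof}
Given a basis $\eta_1,\ldots,\eta_r$ of the space of $1$-forms of $L$, define an $n\times r$ matrix $J=(J_{ij})$ and a form $\Theta$ by
$$
\frac{d\alpha_i}{\alpha_i}=\sum_{j=1}^rJ_{ij}\eta_j,\qquad
\Theta=\det(J^TJ)\,(\eta_1\wedge\ldots\wedge\eta_r)^{\otimes2}.
$$
The form $\Theta$ does not depend on the basis. If the $\eta_j$ are forms of $F$, then the Galois group of $L/F$ permutes the rows of $J$, so all entries of $J^TJ$ lie in $F$. In particular, $\Theta$ is a form on $F$.

We first show that $\Theta\ne0$, by passing to leading exponents as in tropical geometry. Number the roots so that $\alpha_1,\ldots,\alpha_r$ are algebraically independent, and take $\eta_j=d\alpha_j/\alpha_j$. The field of Hahn series over $\Bbbk$ in $\alpha_1,\ldots,\alpha_r$, with exponents in the lexicographically ordered group $\Q^r$, is algebraically closed. So we can embed $L$ in it and write
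$$
\alpha_i=\gamma_i\alpha_1^{\nu_{i1}}\cdots\alpha_r^{\nu_{ir}}(1+\xi_i),
\qquad \gamma_i\in\Bbbk^*,\quad \nu_{ij}\in\Q,
$$
where $\xi_i$ has positive order. The derivations $\alpha_j\,\partial/\partial\alpha_j$ act on series term by term. Hence $J_{ij}-\nu_{ij}$ has positive order, and the constant term of $\det(J^TJ)$ is $\det(\nu^T\nu)$, where $\nu=(\nu_{ij})$. The matrix $\nu$ is real, and its first $r$ rows form the identity matrix. So $\det(\nu^T\nu)>0$, and $\Theta\ne0$.

Now let $v$ be a divisorial valuation of $F$, and take~\eqref{eq:basis} as the basis $\eta_1,\ldots,\eta_r$. Let $w$ be a divisorial valuation of $L$ with $w|_F=ev$, and let $\pi$ be a uniformiser for $w$. Since $t/\pi^e$ is a unit, $dt/t-e\,d\pi/\pi$ is an $\cO_w$-linear combination of $d\pi,ds_2,\ldots,ds_r$. Therefore~\eqref{eq:basis} is also a basis of $\cL_w$. Thus $J$ has entries in $\cO_w$, and $J^TJ$ has entries in $\cO_v$. This proves~(i).

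Suppose that $v$ is affine. If $v(a_0)\ge1$, then~(ii) and~(iii) follow from~(i). So assume that $v(a_0)=0$, in which case all $\alpha_i$ are units of $\cO_w$.

Let $\partial_1,\ldots,\partial_r$ be the derivations of $L$ dual to~\eqref{eq:basis}, so that $J_{ij}=\partial_j\alpha_i/\alpha_i$. They satisfy $w(\partial_jg)\ge w(g)$, and so induce derivations of the residue field of $w$. The residues of the $\alpha_i$ generate a field of transcendence degree $\tau(v)$. Hence the reduction of $J$ has rank at most $\tau(v)$, and the same holds for the reduction of $J^TJ$. But $J^TJ$ is a matrix over the smaller ring $\cO_v$. Its Smith normal form over that ring gives
$$
v(\Theta)=v\bigl(\det(J^TJ)\bigr)\ge r-\tau(v).
$$
This proves~(ii), and also~(iii) when $\tau(v)\le r-2$.

It remains to treat the case $e=1$. Then each $d\alpha_i$ is an $\cO_w$-linear combination of $dt,ds_2,\ldots,ds_r$. So the first column of $J$ is divisible by $t$, and $\det(J^TJ)$ is divisible by $t^2$.
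\end{proof}

\subsection{Ramification under specialisation}
\label{sec:spec}

Suppose now that $Y\subseteq\A^n$ is irreducible of positive dimension, and that $\cI_n\cap Y$ is Zariski dense in $Y$. Then $Y$ is defined over $\Q$, we have $a_0\Disc(\varphi)\ne0$, and $\varphi$ is irreducible over $F_0=\Q(Y)$. The next lemma is a simple case of the description of ramification in specialised covers that goes back to Beckmann~\cite{Beck}. We give a direct proof.

\begin{lemma}
\label{lem:spec}
Let $v$ be a branch valuation. There are $t,\psi\in F_0$ with $v(t)=1$ and $v(\psi)=0$, and a closed subset $Y_0\subsetneq Y$, with the following properties for every $H\ge2$ and every $f\in\cI_n(H)\cap(Y\setminus Y_0)$:
\begin{itemize}
\item[(i)] $t(f)$ and $\psi(f)$ are non-zero integers of size at most $H^{O(1)}$;
\item[(ii)] every prime that divides $t(f)$ exactly once also divides $\rho(f)\psi(f)$.
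\end{itemize}
\end{lemma}

\begin{proof}
Extensions of the field of constants are unramified. So the restriction $v_0$ of $v$ to $F_0$ has value group $\Z$, and it ramifies in $K_0=F_0[X]/(\varphi)$. Choose $\beta\in K_0$ that is a uniformiser at every place above $v_0$, and let
$$
X^n+b_{n-1}X^{n-1}+\ldots+b_0
$$
be its characteristic polynomial over $F_0$. Then $v(b_j)\ge1$ for all $j$. The number $k=v(b_0)$ is the sum of the residue degrees of the places above $v_0$. Since one of these places is ramified, $k<n$.

Let $A$ be the integral closure of $\Z[a_0,\ldots,a_{n-1}]$ in $F_0$. Then $A\otimes\Q$ is the coordinate ring of the normalisation of $Y$ over $\Q$. As $\tau(v)=r-1$, the valuation ring of $v_0$ is the localisation of $A\otimes\Q$ at a prime of height one. We can therefore choose $t\in A$ with $v(t)=1$, and then $\psi\in A$ with $v(\psi)=0$ such that
\begin{equation}
\label{eq:int}
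\psi t^k/b_0\in A\qquad\text{and}\qquad\psi b_j/t\in A,\quad 0\le j<n.
\end{equation}
Write $\beta$ as a polynomial in the class of $X$ with coefficients in $F_0$. Choose $Y_0$ so that these coefficients, and the functions $t^{\pm1}$, $\psi^{\pm1}$ and $b_0^{-1}$, are regular on $Y\setminus Y_0$.

If an element of $A$ is regular at $f\in\cI_n(H)\cap Y$, then its value at $f$ is rational. Its equation of integral dependence shows that this value is an integer of size at most $H^{O(1)}$. This gives~(i).

Let the prime $p$ divide $t(f)$ exactly once, and suppose that $p\nmid\psi(f)$. By~\eqref{eq:int}, the $p$-adic order of each $b_j(f)$ is positive, and that of $b_0(f)$ is at most $k<n$. The $b_j(f)$ are the coefficients of the characteristic polynomial of the specialisation of $\beta$, which is an element of $\Q[X]/(f)$. So the $n$ roots of this polynomial have positive $p$-adic orders whose sum is less than $n$. One of these orders lies strictly between $0$ and $1$. Hence $p$ ramifies in $\Q[X]/(f)$.
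\end{proof}

\subsection{Polynomials defining a given field}

For the lower bound and for Corollary~\ref{cor:fields} we need a standard application of the geometry of numbers.

\begin{lemma}
\label{lem:lower}
There is a constant $C_0$, depending only on $n$, such that a field $K$ of degree $n$ and discriminant $\Delta$ is defined by $\gg H|\Delta|^{-1/2}$ polynomials in $\cI_n(H)$ whenever $H\ge C_0|\Delta|^{n/2}$.
\end{lemma}

\begin{proof}
Write $\|\beta\|$ for the largest absolute value of a conjugate of $\beta$. By Minkowski's second theorem there are linearly independent algebraic integers $\beta_1,\ldots,\beta_n\in K$ with $\prod_i\|\beta_i\|\ll|\Delta|^{1/2}$. Each factor is at least $1$, so each is $O(|\Delta|^{1/2})$.

Put $B=cH^{1/n}$, where $c>0$ is small in terms of $n$, and consider
$$
\alpha=m_1\beta_1+\ldots+m_n\beta_n,\qquad m_i\in\Z,\quad |m_i|\le B/\|\beta_i\|.
$$
There are $\gg H|\Delta|^{-1/2}$ such elements. If $C_0$ is large, then their characteristic polynomials have all coefficients less than $H$ in absolute value, and each $m_i$ takes at least $2n^2$ values. The discriminant of the characteristic polynomial is a non-zero polynomial of degree $n(n-1)$ in the $m_i$. So at least half of the elements $\alpha$ generate $K$. At most $n$ of them share a minimal polynomial.
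\end{proof}

\section{Proof of Theorem~\ref{thm:T}}

\subsection{Lifting the polynomials}

Since $1\le\rho(f)\ll H^{2n-2}$, we may assume that $R\ll H^{2n-2}$. Fix $\eps>0$. We prove the following statement by induction on $\dim Y$:

\medskip
\noindent\emph{For every closed set $Y\subseteq\A^n$, the number of $f\in\cI_n(H)\cap Y$ with $f(0)=a$ and $\rho(f)\in\cJ$ is $O(R^{1/2}H^\eps)$, with an implied constant that depends only on $Y$ and $\eps$.}
\medskip

The theorem is the case $Y=\A^n$. None of the varieties constructed below depends on $H$, $a$ or $\cJ$.

We replace $Y$ by the Zariski closure of $\cI_n\cap Y$ and treat its components separately. The statement is trivial for a point, so we may assume that $Y$ is as in Section~\ref{sec:spec}. Let $v_1,\ldots,v_s$ be the branch valuations of $F=\Bbbk(Y)$, where possibly $s=0$. Let $t_i$ and $\psi_i$ be the functions that Lemma~\ref{lem:spec} attaches to $v_i$, and let $Y_0$ be the union of the corresponding closed subsets. The induction hypothesis covers the polynomials in $Y_0$.

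Take $f\in\cI_n\cap(Y\setminus Y_0)$ and put $\rho=\rho(f)$. Let $y_i$ be the product of the primes that divide $t_i(f)$ exactly once. Then $t_i(f)/y_i$ is a square times a cube, and $y_i$ divides $\rho\,\psi_i(f)$ by Lemma~\ref{lem:spec}. Also $\rho$ divides $\Disc(f)$. So there are non-zero integers $\rho',y_i',z_i,z_i'$ such that
\begin{equation}
\label{eq:lift}
\rho\rho'=\Disc(f),\qquad
y_iz_i^2(z_i')^3=t_i(f),\qquad
y_iy_i'=\rho\,\psi_i(f)
\end{equation}
for $i=1,\ldots,s$. We fix one choice for each $f$, and call
$$
\mathbf{x}(f)=\bigl(a_0,\ldots,a_{n-1},\rho,\rho',(y_i,y_i',z_i,z_i')_{i\le s}\bigr)\in\Z^N,
$$
where $N=n+2+4s$, the \emph{lift} of $f$. If $f\in\cI_n(H)$, then all its coordinates have size at most $H^{O(1)}$, with an exponent that depends only on $Y$.

It is now enough to prove that, for every closed set $V\subseteq\A^N$,
\begin{equation}
\label{eq:goal}
\begin{split}
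\#\{f\in\cI_n(H)\cap(Y\setminus Y_0):~&f(0)=a,\ \rho(f)\in\cJ,\\
&\qquad \mathbf{x}(f)\in V\}\ll R^{1/2}H^\eps,
\end{split}
\end{equation}
where the constant may depend on $V$. We use a second induction, on $\dim V$. As before, we may assume that $V$ is irreducible and that the lifts lying in $V$ are dense in it. In particular, $V$ is defined over $\Q$ and projects into $Y$. If this projection is not dominant, then~\eqref{eq:goal} follows from the first induction hypothesis. So we assume that it is dominant. Then $\dim V\ge1$, and $F$ is a subfield of $E=\Bbbk(V)$.

\subsection{Removing the poles}

From now on $\rho,\rho',y_i,y_i',z_i,z_i'$ denote coordinate functions on $V$, which we call the \emph{new coordinates}. By density, the relations~\eqref{eq:lift} hold in $E$:
\begin{equation}
\label{eq:rel}
\rho\rho'=\Disc(\varphi),\qquad y_iz_i^2(z_i')^3=t_i,\qquad y_iy_i'=\rho\psi_i.
\end{equation}
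Thus the new coordinates are non-zero. They generate $E$ over $F$, so we can choose among them a transcendence basis $g_1,\ldots,g_h$ of $E/F$, possibly empty. With $\Theta$ as in Lemma~\ref{lem:form}, put
$$
\theta=\frac{dg_1}{g_1}\wedge\ldots\wedge\frac{dg_h}{g_h},\qquad
\omega=\rho\cdot\bigl((a_0^2\Theta)*\theta\bigr).
$$
This is a non-zero bicanonical form on $E$. We verify the hypotheses of Lemma~\ref{lem:count}, with weight $1$ for $a_0$, weight $1/2$ for $\rho$, and weight $0$ for all other coordinates.

Let $w$ be a divisorial valuation of $E$. Since $w(\theta)\ge0$, we see from~\eqref{eq:pullback} and Lemma~\ref{lem:form}(i) that
$$
w(\omega)\ge w(\rho)+2w(a_0).
$$
This gives hypothesis~(i).

For hypothesis~(ii), suppose that all coordinates lie in $\cO_w$. We must show that $w(\omega)\ge2$.

If $w$ is trivial on $F$, then~\eqref{eq:rel} shows that all new coordinates are units of $\cO_w$. So $w(\omega)\ge2$ by~\eqref{eq:trivial}.

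Otherwise $w|_F=ev$, where $v$ is an affine valuation of $F$, and~\eqref{eq:pullback} gives
\begin{equation}
\label{eq:order}
w(\omega)\ge w(\rho)+e\,v(a_0^2\Theta).
\end{equation}
By Lemma~\ref{lem:form}, the last term is at least $2$ unless $e=1$ and $v=v_i$ for some $i$. In that case $w(t_i)=1$ and $w(\psi_i)=0$. The second relation in~\eqref{eq:rel} gives
$$
w(y_i)+2w(z_i)+3w(z_i')=1
$$
in non-negative integers, so $w(y_i)=1$. The third relation then gives $w(\rho)\ge1$. Hence~\eqref{eq:order} and Lemma~\ref{lem:form}(ii) again yield $w(\omega)\ge2$.

\subsection{Completing the induction}

The lifts counted in~\eqref{eq:goal} are distinct integral points of $V$. They lie in a box whose side has length $1$ for the coordinate $a_0$, length $R$ for the coordinate $\rho$, and length $H^{O(1)}$ for each other coordinate.

Apply Lemma~\ref{lem:count} with a sufficiently small $\eps'>0$ in place of $\eps$. It gives a closed subset $V_0\subsetneq V$ outside which the number of these lifts is
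$$
\ll R^{1/2+\eps'}H^{O(\eps')}\ll R^{1/2}H^\eps.
$$
The lifts in $V_0$ are covered by the second induction hypothesis. This proves~\eqref{eq:goal}, and with it the theorem. \qed

\section{Proofs of the Remaining Results}

\subsection{Proof of Theorems~\ref{thm:N} and~\ref{thm:M}}

The constant term of $f\in\cI_n(H)$ takes $O(H)$ values. The value of $\Delta(f)$ determines $\rho(f)$, so Theorem~\ref{thm:T} with $R=1$ gives $N_n(H,\Delta)\le H^{1+o(1)}$. The lower bound in Theorem~\ref{thm:N} is Lemma~\ref{lem:lower} for any one field of degree $n$.

If $|\Delta(f)|\le D$, then $\rho(f)\le D$. So Theorem~\ref{thm:M} follows in the same way, with $\cJ=[0,D]$. \qed

\subsection{Proof of Corollary~\ref{cor:fields}}

Take $H=C_0D^{n/2}$. By Lemma~\ref{lem:lower} and Theorem~\ref{thm:M}, the number of fields with discriminant of size at most $D$ is
$$
\ll H^{-1}D^{1/2}M_n(H,D)\le D^{1+o(1)}.
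$$
Likewise, with $H=C_0|\Delta|^{n/2}$, the number of fields of discriminant $\Delta$ is
$$
\ll H^{-1}|\Delta|^{1/2}N_n(H,\Delta)\le|\Delta|^{1/2+o(1)}
$$
by Theorem~\ref{thm:N}. \qed

\subsection{Proof of Corollary~\ref{cor:distinct}}

The upper bound is trivial. Fix a small $\eps>0$, and let $\cG$ be the set of $f\in\cI_n(H)$ that have Galois group $S_n$ and satisfy
$$
a_{n-1}\ge H/2\qquad\text{and}\qquad|\Delta(f)|\ge H^{2n-2-2\eps}.
$$
Hilbert's irreducibility theorem and Theorem~\ref{thm:M} give $\#\cG\gg H^n$. So it is enough to show that each value $\Delta$ is taken at most $H^{\eps+o(1)}$ times on $\cG$.

Let $f\in\cG$ have $\Delta(f)=\Delta$ and roots $\alpha_1,\ldots,\alpha_n$, and put
$$
g=\prod_{i\ne j}(X-\alpha_i+\alpha_j)\in\Z[X].
$$
The roots of $g$ are distinct. Otherwise there would be a non-zero rational linear relation among the $\alpha_i$ with coefficient sum zero. As $S_n$ acts irreducibly on the space of rational vectors with sum zero, this would force $\alpha_1=\alpha_2$. Since $S_n$ permutes the roots of $g$ transitively, we get $g\in\cI_{n(n-1)}(H^{O(1)})$.

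The number $\rho(g)$ divides $\Delta$, so it takes at most $H^{o(1)}$ values. Also $g(0)=\pm\Disc(f)=\pm\Delta m^2$ with an integer $m\ll H^\eps$. By Theorem~\ref{thm:T} in degree $n(n-1)$, there are at most $H^{\eps+o(1)}$ possibilities for $g$.

Given $g$, there are $O(1)$ choices for the differences $\alpha_i-\alpha_1$. These determine $f$ up to a translation $f(X+k)$. Here $k$ is an algebraic integer, and it is rational, as we see from the traces. So $k\in\Z$.

Finally, a polynomial in $\cG$ has Mahler measure $O(H)$ and a root of size at least $H/(2n)$, so its other $n-1$ roots are $O(1)$. Suppose that both $f$ and $f(X+k)$ lie in $\cG$. Since $2(n-1)>n$, there is an index $i$ for which both $\alpha_i$ and $\alpha_i-k$ are $O(1)$. Hence $k=O(1)$, and each $g$ comes from $O(1)$ polynomials in $\cG$. \qed

\section{Concluding Comments}

\subsection{Polynomials that are not monic}

Let $f\in\Z[X]$ be irreducible of degree $n$, with height less than $H$ and leading coefficient $a_n$. Then $a_n^{n-1}f(X/a_n)$ lies in $\cI_n(H^n)$, defines the same field, and has constant term $a_n^{n-1}a_0$. Applying Theorem~\ref{thm:T} for each pair $(a_0,a_n)$, we obtain the analogues of Theorems~\ref{thm:N} and~\ref{thm:M} for such polynomials, with the upper bounds $H^{2+o(1)}$ and $H^{2+o(1)}D^{1/2}$.

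\subsection{What remains open}

The factor $H^{o(1)}$ in Theorem~\ref{thm:N} cannot be dropped, since a fixed totally real field is defined by $\gg H(\log H)^{n-1}$ polynomials in $\cI_n(H)$, see~\cite{Wid}. We expect that $N_n(H,\Delta)\ll H(\log H)^{n-1}$ uniformly in $\Delta$. Our argument does not prove this, because it applies Lemma~\ref{lem:fibres} to varieties whose dimension and degree grow as $\eps\to0$.

Nor does it prove that there are only $|\Delta|^{o(1)}$ fields of degree $n$ and discriminant $\Delta$. The loss of $|\Delta|^{1/2}$ in Corollary~\ref{cor:fields} comes from the covolume of the ring of integers in Lemma~\ref{lem:lower}.

\begin{thebibliography}{99}

\bibitem{Alp} L. Alp\"oge et al., `Uniform Bombieri--Lang', Lean formalisation; quoted here from~\cite[Theorem~2.16 and Remark~2.17]{BP}.

\bibitem{AGLLSZ} T. C. Anderson, A. Gafni, R. J. Lemke Oliver, D. Lowry-Duda, G. Shakan and R. Zhang, `Quantitative Hilbert irreducibility and almost prime values of polynomial discriminants', {\it Intern. Math. Res. Notices\/}, {\bf 2023} (2023), 2188--2214.

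\bibitem{BBM} L. Bary-Soroker, O. Ben-Porath and V. Matei, `Probabilistic Galois theory: the square discriminant case', {\it Bull. London Math. Soc.\/}, {\bf 56} (2024), 2162--2177.

\bibitem{Beck} S. Beckmann, `On extensions of number fields obtained by specializing branched coverings', {\it J. Reine Angew. Math.\/}, {\bf 419} (1991), 27--53.

\bibitem{BP} O. Ben-Porath, `Enumerative Galois theory via uniform Bombieri--Lang', {\it Preprint\/}, 2026, arXiv:2612.46628.

\bibitem{Bha} M. Bhargava, `Galois groups of random integer polynomials and van der Waerden's Conjecture', {\it Ann. Math.\/}, {\bf 201} (2025), 339--377.

\bibitem{DOS} R. Dietmann, A. Ostafe and I. E. Shparlinski, `Discriminants of fields generated by polynomials of given height', arXiv:1909.00135.

\bibitem{Duke} W. Duke, `Bounds for arithmetic multiplicities', {\it Proc. Intern. Congress Math., Vol.~II\/} (Berlin, 1998), 163--172.

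\bibitem{ElVe} J. S. Ellenberg and A. Venkatesh, `The number of extensions of a number field with fixed degree and bounded discriminant', {\it Ann. Math.\/}, {\bf 163} (2006), 723--741.

\bibitem{KM} J. Koll\'ar and S. Mori, {\it Birational geometry of algebraic varieties\/}, Cambridge Univ. Press, 1998.

\bibitem{LOT1} R. J. Lemke Oliver and F. Thorne, `Upper bounds on polynomials with small Galois group', {\it Mathematika\/}, {\bf 66} (2020), 1054--1059.

\bibitem{LOT2} R. J. Lemke Oliver and F. Thorne, `Upper bounds on number fields of given degree and bounded discriminant', {\it Duke Math. J.\/}, {\bf 171} (2022), 3077--3087.

\bibitem{Sch} W. M. Schmidt, `Number fields of given degree and bounded discriminant', {\it Ast\'erisque\/}, {\bf 228} (1995), 189--195.

\bibitem{Wid} M. Widmer, `Integral points of fixed degree and bounded height', {\it Intern. Math. Res. Notices\/}, {\bf 2016} (2016), 3906--3943.

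\end{thebibliography}

\end{document}
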